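\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=3.3cm]{geometry}
\usepackage{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{question}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZC}{\mathcal{ZC}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\MR}{M\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\lk}{\operatorname{Lk}}

\title{Zariski-constructible sets and the failure of the embedded Nash--Tognoli theorem for singular sets}
\author{Claude}
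\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every compact smooth submanifold of $\R^n$ is isotopic to an algebraic subset of $\R^n$. This was conjectured by Nash, proved in $\R^{n+1}$ by Akbulut and King, and recently proved in $\R^n$ by Banecki. We show that the corresponding statement for singular sets is false, and that no fixed number of extra variables repairs it.

For every $k$ and every $n\ge 20(k+8)$, we construct a compact Zariski-constructible subset of $\R^n$ which is not homeomorphic to any algebraic subset of $\R^{n+k}$. It is the image of a compact algebraic set under an injective regular map, and its worst singularities are Whitney umbrellas. The same conclusion holds for some Zariski-constructible hypersurfaces. Locally, there are germs of regulous functions on $\R^n$ whose zero sets are not homeomorphic to any real analytic germ in $\R^{n+k}$. The linear growth of $k$ with $n$ is optimal.

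The obstruction is a lifting property of the fundamental class in Real cobordism.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

There are two basic problems about the topology of real algebraic sets. The abstract problem asks which spaces are homeomorphic to an algebraic set. The embedded problem asks which subsets of a given $\R^n$ can be realized by polynomial equations in the same $n$ variables.

For compact smooth manifolds, both are solved. Nash \cite{Nas52} and Tognoli \cite{Tog73} settled the abstract problem. Akbulut and King \cite{AK92a} showed that a compact smooth submanifold of $\R^n$ can be moved onto a nonsingular algebraic set by a small isotopy of $\R^{n+1}$. In 2026, Banecki \cite{Ban26a} removed the extra variable, as Nash had conjectured.

For singular spaces, the abstract problem has many obstructions, due to Sullivan \cite{Sul71}, Akbulut and King \cite{AK92b}, Coste and Kurdyka \cite{CK92}, and McCrory and Parusi\'nski \cite{MP97}. These are congruences between Euler characteristics, and they do not involve the number of variables. Suppose now that a compact polyhedron in $\R^n$ is homeomorphic to some algebraic set. To our knowledge, no obstruction to realizing it in $\R^n$ itself was known.

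Zariski-constructible sets isolate this last step. Following Campesato, Monnier and Savi \cite{CMS26}, we call a Boolean combination of algebraic sets a \emph{$\ZC$-set}. The Euclidean closed $\ZC$-subsets of $\R^n$ are the zero sets of regulous functions \cite{FHMM16}, and also of the $\ZC^k$-functions of \cite{CMS26}, that is, of $\mathcal C^k$ functions whose graph is a $\ZC$-set. These rings of functions satisfy the Nullstellensatz and Cartan's Theorems A and B. The compact $\ZC$-sets are exactly the images of compact algebraic sets under injective regular maps (Proposition \ref{prop:model}), so they pass every test for the abstract problem.

By the Nash--Tognoli theorem and Weierstrass approximation, a compact smooth submanifold of $\R^n$ is isotopic to a $\ZC$-set. The difficulty in \cite{AK92a,Ban26a} is to pass from this $\ZC$-set to an algebraic one. The singular version of Nash's embedded problem is therefore the following.

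\begin{question}
Is every compact $\ZC$-subset of $\R^n$ isotopic, or at least homeomorphic, to an algebraic subset of $\R^n$? If not, does a bounded number of extra variables suffice?
\end{question}

The standard examples suggest a positive answer. For instance, the canopy of Cartan's umbrella is a $\ZC$-set which is not algebraic, but it is a topological plane. We prove that the answer to both questions is negative.

\subsection{$\ZC$-sets, algebraic embeddings and main results}

We work over $\R$. Unless otherwise stated, topological terms refer to the Euclidean topology, and $H_*$ and $H^*$ have coefficients in $\Z_2$. The \emph{Whitney umbrella} of $\R^5$ is
\[
\mathcal U=\{(\xi,\zeta,h)\in\R^2\times\R^2\times\R\,:\,\zeta_i\zeta_j=h\,\xi_i\xi_j\text{ for all }i,j\}.
\]
It is the union of the $h$-axis and the image of $(\xi,s)\mapsto(\xi,s\xi,s^2)$.

\begin{thm*}[Main Theorem]
Let $k\ge0$ and $n\ge 20(k+8)$ be integers.
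\begin{enumerate}[label=(\roman*),nosep]
\item There is a compact $\ZC$-set $X\subset\R^n$ of dimension $n-3$ which is not homeomorphic to any algebraic subset of $\R^{n+k}$. It is locally diffeomorphic to open subsets of $\mathcal U\times\R^{n-6}$.
\item There is a compact $\ZC$-set of pure dimension $n-1$ in $\R^n$ which is not homeomorphic to any algebraic subset of $\R^{n+k}$.
\item There is a closed $\ZC$-subset of $\R^n$ whose germ at the origin is not homeomorphic to any germ of real analytic subset of $\R^{n+k}$.
\end{enumerate}
\end{thm*}

The homeomorphisms excluded here need not be semialgebraic, nor extend to the ambient space. The set in (i) cannot even be approximated as a cycle: it has a neighborhood in $\R^{n+k}$ in which it is not homologous to any compact algebraic set of the same dimension (see Theorem \ref{thm:main}). By (iii), there are germs of regulous functions, of any prescribed finite class of differentiability, which are not topologically equivalent to analytic germs.

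A compact $\ZC$-set of dimension $d$ is always homeomorphic to an algebraic subset of $\R^{2d+1}$, by Proposition \ref{prop:model}. This determines the order of growth of the number of extra variables.

\begin{cor*}
Let $\mu(n)$ be the least $m$ such that every compact $\ZC$-subset of $\R^n$ is homeomorphic to an algebraic subset of $\R^m$. For $n\ge160$,
\[
\lfloor n/20\rfloor-8<\mu(n)-n<n.
\]
\end{cor*}

Let us describe the obstruction. Complex conjugation acts on the complex cobordism spectrum, giving Landweber's Real cobordism $\MR$ \cite{Lan68}. Denote by $\sigma$ the sign representation of $\operatorname{Gal}(\C/\R)$.

\begin{thm*}[Lifting of the fundamental class]
If $Y\subset\R^{d+c}$ is a compact algebraic set of dimension $d$, then its fundamental class lies in the image of $\MR_{d-c\sigma}(Y)\to H_d(Y)$.
\end{thm*}

Here the action on $Y$ is trivial. So this is a condition on the topological space $Y$ alone, and it depends on the codimension $c$. We prove it in Section \ref{sec:2} by a Pontryagin--Thom construction.

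The main work is to show that the condition can fail for large $c$. In Section \ref{sec:3} we build a pair of spaces from three finite $2$-groups, and show that certain classes of degree $2$ on it do not lift. In Section \ref{sec:4} we realize one of these classes by a $\ZC$-set. We start from an algebraic family of Whitney umbrellas and change the normal bundle of their common handle. This preserves constructibility, but it is incompatible with the complex sheets which meet along the handle.

Several earlier ideas are related to ours. Benedetti and Ded\`o \cite{BD84} found cohomology classes of smooth manifolds which are algebraic on no nonsingular model; see \cite{Ben22} for later results. Lifting cycle classes to cobordism by resolution of singularities is due to Totaro \cite{Tot97}. Closest to the present paper, Banecki \cite{Ban26b} introduced invariants of nonsingular real varieties based on Real-oriented cohomology theories, including $\MR$. He used an equivariant Pontryagin--Thom construction to obstruct the approximation of smooth submanifolds inside a fixed variety, with computations in singular cohomology and $K$-theory. Finally, Kitchloo and Wilson \cite{KW08} applied a theory derived from $\MR$ to nonimmersions of projective spaces.

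\section{Topological properties of compact $\ZC$-sets and algebraic sets}\label{sec:2}

\subsection{Algebraic models of $\ZC$-sets}

The next statement may be known to specialists. Its proof is in the spirit of the algebraic blowing down of \cite{AK92b}.

\begin{prop}\label{prop:model}
A compact set $X\subset\R^n$ is a $\ZC$-set if and only if it is the image of a compact algebraic set under an injective regular map. In this case, $X$ is homeomorphic to an algebraic subset of $\R^{2d+1}$, where $d=\dim X$.
\end{prop}

\begin{proof}
Injective regular images of algebraic sets are $\ZC$-sets, see \cite{Par04} or \cite[Prop.\,3.3]{CMS26}.

Conversely, let $X$ be a compact $\ZC$-set. Consider the continuous maps $f:X\to\R^l$ which are regular on each piece of some finite partition of $X$ into Zariski locally closed sets. Call an algebraic set $S\subset\R^n$ \emph{good} if the graph $\Gamma$ of some such $f$ coincides with its Zariski closure over $\R^n\setminus S$. The set $\R^n$ is good. Let $S$ be a minimal good set. It suffices to prove that $S=\varnothing$, since then $\Gamma$ is algebraic.

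Suppose that $S\ne\varnothing$. Choose an algebraic set $S'\subsetneq S$ such that $S\setminus S'$ is either disjoint from $X$ or contained in one piece of the partition. The union of $S'\times\R^l$ and the part of $\Gamma$ over $S\setminus S'$ is then the zero set of a polynomial $z$. Let $s\ge0$ be a polynomial with zero set $S$. On the compact set $\Gamma$, the function $z$ vanishes wherever $s$ does. By the {\L}ojasiewicz inequality, there are $C>0$ and $\nu\ge1$ such that $z^{2\nu}<Cs$ on $\Gamma_0=\Gamma\cap\{s\ne0\}$. As $\Gamma_0$ is Zariski locally closed, the Positivstellensatz \cite[\S4.4]{BCR} gives regular functions $w_j$ on $\Gamma_0$ with
\[
Cs=z^{2\nu}+\textstyle\sum_j w_j^2 .
\]
This identity shows that the $w_j$ extend continuously by zero to $\Gamma$. Add them to the components of $f$. The new graph coincides with its Zariski closure over $\R^n\setminus S$. It also does so over $S\setminus S'$, where the identity forces $z=0$ and $w_j=0$. Hence $S'$ is good, a contradiction.

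Finally, a generic real linear map to $\C^{2d+1}$ is finite and injective on the complexification of $\Gamma$. Its image is an algebraic set defined over $\R$, whose real points are the images of the points of $\Gamma$.
\end{proof}

In particular, a compact $\ZC$-set $X$ of dimension $d$ has a \emph{fundamental class} $[X]\in H_d(X)$, the sum of the $d$-simplices of a triangulation \cite[Ch.\,11]{BCR}. It is the unique class which is locally nonzero wherever $X$ is a $d$-manifold, so it is preserved by homeomorphisms.

\subsection{A detour to Real cobordism}\label{sub:MR}

Let $G=\operatorname{Gal}(\C/\R)$, and let $\rho=1+\sigma$ be the representation $\C$. Equivariant cohomology is graded by the elements $\alpha=i+j\sigma$, and we put $|\alpha|=i+j$. The action on a space is trivial unless we specify one. A \emph{Real bundle} is a complex vector bundle on a $G$-space with a compatible antilinear involution. We use the following facts, see \cite[\S2]{HK01} and \cite[\S5]{HHR16}.

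\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $\MR$ is a commutative ring $G$-spectrum, built from the Thom spaces $MU(j)$ with complex conjugation. Its underlying spectrum is $MU$, and its geometric fixed point spectrum is $MO$.

\item\label{R2} Let $J$ be an $\MR$-module and $P$ a $G$-space, or a pair of $G$-spaces. A Real line bundle on $P$ has an Euler class $e$ of degree $\rho$. Its circle bundle $p:\Sigma\to P$ satisfies $p^*e=0$, and there is a natural exact Gysin sequence
\[
J^{\alpha}(P)\xrightarrow{p^*}J^{\alpha}(\Sigma)\xrightarrow{p_!}J^{\alpha-\sigma}(P)\xrightarrow{\ e\ }J^{\alpha+1}(P).
\]
Moreover $J^\star(P\times\C P^\infty)=J^\star(P)[[t]]$, where $G$ acts on $\C P^\infty$ by conjugation and $t$ is the universal Euler class. Euler classes of tensor products are given by a formal group law.

\item\label{R3} The restriction $\pi^G_{j\rho}\MR\to MU_{2j}$ is an isomorphism, and it takes this formal group law to the universal one (see also \cite[Thm.\,4.11]{HK01} and \cite[\S3.1]{HM17}). We identify these two groups.
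\end{enumerate}

Let $a\in\MR^{\sigma}(\pt)$ be the class of the inclusion $S^0\subset S^\sigma$. Its underlying class is zero. Hence $a$ kills all transfers from the trivial subgroup, and it kills the reduced cohomology of every induced space $G_+\wedge P$.

For $c\ge1$, consider the ordinary spectrum
\[
R_c=(S^{c\sigma}\wedge\MR)^G .
\]
If the action on $P$ is trivial, then $R_c^j(P)=\MR^{j+c\sigma}(P)$ and $(R_c)_j(P)=\MR_{j-c\sigma}(P)$. Passing to geometric fixed points gives a map
\[
\varphi:R_c\to MO\to H\Z_2 .
\]
The fibre of $R_c\to MO$ is the homotopy orbit spectrum $(S^{c\sigma}\wedge\MR)_{hG}$, which has no homotopy below degree $c$. Therefore
\begin{equation}\label{eq:pi0}
\MR^{c\sigma}(\pt)=\{0,a^c\},\qquad\varphi(a^c)=1,\qquad 2a=0.
\end{equation}
In particular, signs can be ignored on multiples of $a$.

\begin{notation}
Let $B=\R P^\infty$, and let $\gamma:S^1\to B$ be the loop $\R P^1$. If $x$ is a real line bundle, or a character with values in $\{\pm1\}$, then $\bar x$ denotes the Euler class of its complexification.

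For $\xi\in J^\alpha(P)$ and a loop $\ell:S^1\to P^G$, let $\xi[\ell]\in J^{\alpha-1}(\pt)$ be the reduced component of $\ell^*\xi$. It is additive in $\ell\in\pi_1(P^G)$. If $x$ is the tautological bundle on $B$, then $\bar x[\gamma]=a$, because $\R P^1\subset\C P^1$ is the inclusion $S^1\subset S^\rho$.
\end{notation}

Let $\mathbb S\cong S^\sigma$ be the unit circle of $\C$. For the trivial circle bundle $p:P\times\mathbb S\to P$ we have
\begin{equation}\label{eq:loc}
a\,p_!\xi=\xi|_{P\times\{1\}}-\xi|_{P\times\{-1\}}.
\end{equation}
Indeed, both sides vanish on classes pulled back from $P$. On classes vanishing along $P\times\{-1\}$, the map $p_!$ is the desuspension up to sign, and \eqref{eq:loc} is the definition of $a$.

\subsection{Lifting of the fundamental class}

\begin{defn}
A homology or cohomology class mod $2$, of a space or of a pair, is \emph{$c$-liftable} if it lies in the image of the map induced by $\varphi:R_c\to H\Z_2$.
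\end{defn}

Continuous maps preserve $c$-liftable classes. So does the Alexander duality isomorphism $H_j(X)\cong H^{m-j}(\R^m,\R^m\setminus X)$ for a compact semialgebraic set $X\subset\R^m$, since it exists for every spectrum and is natural in the spectrum.

\begin{thm}\label{thm:lift}
Let $c\ge1$ and let $Y\subset\R^{d+c}$ be a compact algebraic set of dimension $d$. Then $[Y]$ is $c$-liftable.
\end{thm}

\begin{proof}
Put $m=d+c$. Let $\widetilde Y$ be the manifold of complex points of a projective resolution, defined over $\R$, of the $d$-dimensional components of the complexification $Y_\C$. The map $\pi:\widetilde Y\to\C^m$ is proper and equivariant. It is bijective on real points outside subsets of dimension less than $d$, so $\pi_*[\widetilde Y^G]=[Y]$.

Choose a bounded equivariant smooth embedding $\iota:\widetilde Y\to\C^l$ and a Real bundle $E$ with $T\widetilde Y\oplus E\cong\C^r$. Then $(\pi,\iota,0)$ is a closed embedding in $\C^m\times\C^{l+r}$. Its normal bundle is equivariantly isomorphic to $E\oplus\C^{m+l}$, a Real bundle of rank $c+l+r$. Collapsing the complement of a thin invariant tubular neighborhood gives a $G$-map
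\[
\C^m_+\wedge S^{(l+r)\rho}\to MU(c+l+r)
\]
which is constant outside a prescribed neighborhood of $Y_\C$. As $Y_\C\cap\R^m=Y$, its restriction to $\R^m$ defines a class in
\[
\MR^{c\rho}(\R^m,\R^m\setminus Y)=R_c^{\,c}(\R^m,\R^m\setminus Y).
\]
On fixed points, this map is the Pontryagin--Thom map of $\widetilde Y^G\to\R^m$. So the image of the class under $\varphi$ is Alexander dual to $[Y]$.
\end{proof}

\begin{rem}
The fundamental class of a compact smooth submanifold of codimension $c$ in $\R^m$ is always $c$-liftable, through the inclusion $MO(c)\subset MU(c)$. This agrees with \cite{Ban26a}.
\end{rem}

\section{Classes which do not lift}\label{sec:3}

\subsection{Main result}\label{sub:Z}

Let $D\subset O(2)$ be the group of signed permutation matrices, and let $x:D\to\{\pm1\}$ be the sign of the underlying permutation. Put
\[
\delta=\begin{pmatrix}-1&0\\0&1\end{pmatrix},\qquad
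\kappa=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\tau=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
For every $g\in D$,
\begin{equation}\label{eq:comm}
\delta g=x(g)\,g\delta,\qquad \kappa g=\det(g)\,g\kappa .
\end{equation}
Let $A=\{\pm1,\pm\tau\}$, and let $y$ be the character by which $A$ acts on the vector $(1,1)$. On $A$ we have $x=\det$, and the standard representation is $y\oplus xy$. The characters $x,y$ identify $A$ with $\{\pm1\}^2$. Define
\begin{align*}
\Gamma_+&=\{(g,g')\in D\times D\,:\,x(g)=x(g')\},\\
\Gamma_0&=\{(g,g')\in A\times A\,:\,x(g)=x(g')\},\\
\Gamma_-&=\{(g,g',t)\in A\times D\times\{\pm1\}\,:\,\det g=\det g'\}.
\end{align*}
The group $\Gamma_0$ is a subgroup of $\Gamma_+$, and we embed it in $\Gamma_-$ by setting $t=x(g)y(g)$. Let
\[
Z=B\Gamma_-\ \cup\ \big(B\Gamma_0\times[-1,1]\big)\ \cup\ B\Gamma_+
\]
be the double mapping cylinder. We use the bar construction, so that $Z$ is a CW complex with finite skeleta $Z^{(N)}$. The coordinates $(y(g),t,g')$ identify $B\Gamma_-$ with $B\times B\times BD$. Put
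\[
Z'=(B\vee B)\times BD\subset B\Gamma_- .
\]
Finally, let $T:S^1\times S^1\to B\Gamma_+$ be the torus defined by the commuting elements $(\delta,\delta)$ and $(1,-1)$.

\begin{thm}\label{thm:nolift}
Let $q\ge4$ be a power of $2$, and put $c=2q-4$ and $N=10q$. If $u\in H^2(Z^{(N)},Z'^{(N)})$ is $c$-liftable, then $T^*u=0$.
\end{thm}

We keep this notation until the end of the section. The proof is given in Subsection \ref{sub:proof}. It takes place in a quotient of $\MR$, which we study first.

\subsection{A truncated theory: definition and first properties}

Write $MU_*=\Z[b_1,b_2,\dots]$ with $b_i$ of degree $2i$, and put $v=b_{q-1}$. Let $I$ be the ideal generated by $2$ and the $b_i$ with $i\ne q-1$. Write $[2](t)=\sum_{i\ge1}\lambda_it^i$ for the $2$-series of the universal formal group law. As $q$ is a power of $2$, Lazard's theorem \cite[App.\,A2.1]{Rav86} shows that $\lambda_q$ is an odd multiple of $v$ modulo decomposable elements. By homogeneity,
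\begin{equation}\label{eq:two}
[2](t)\equiv v\,t^q\,\varepsilon(t)\pmod I
\end{equation}
for a power series $\varepsilon$ with $\varepsilon(0)=1$.

For $s\ge1$, form the smash product over $\MR$ of the cofibre $\MR/v^s$ and of all the cofibres $\MR/b_i$ with $i\ne q-1$. Let $J_s$ be the result of applying $\operatorname{Map}(EG_+,-)$ to this module. It is an $\MR$-module under $\MR$, with underlying homotopy groups $\Z[v]/(v^s)$. We put $J=J_5$. No ring structure on $J$ will be needed.

\begin{lemma}\label{lem:J}
The module $J$ has the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item\label{J1} A $G$-map which is a homotopy equivalence of underlying spaces induces an isomorphism on $J^\star$.
\item\label{J2} If the cells of $P$ outside $P'$ have dimension greater than $|\alpha|+8(q-1)$, then $J^\alpha(P,P')=0$.
\item\label{J3} For $i\ne q-1$, the element $b_i^2$ acts as zero on $J$.
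\item\label{J4} $a^{2q-2}v^4\ne0$ in $J^\star(\pt)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By construction, $J$-cohomology is computed by homotopy fixed points. This gives \ref{J1}. It also gives \ref{J2}, since the underlying homotopy of $J$ vanishes above degree $8(q-1)$, and homotopy fixed points preserve such upper bounds.

Multiplication by $b_i$ on $\MR/b_i$ is null on $\MR$, so it factors through the boundary map of the cofibre sequence. It also becomes null when followed by this boundary map. Hence its square is null, and \ref{J3} follows.

For \ref{J4}, use the cofibre sequence
\[
S^{4(q-1)\rho}\wedge J_1\xrightarrow{\ v^4\ }J\longrightarrow J_4 .
\]
The module $J_1$ represents integral Borel cohomology. There $a^i$ is nonzero for all $i$, since it reduces to the generator of $H^i(BG)$. The class $a^{2q-2}v^4$ lies in a homotopy group $\pi^G_\alpha J$ with $|\alpha|=6(q-1)$. The underlying homotopy of $J_4$ vanishes above degree $6(q-1)$, so $\pi^G_{\alpha+1}J_4=0$. Thus the first map is injective in degree $\alpha$.
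\end{proof}

The next two lemmas each hold after multiplication by $av^2$.

\begin{lemma}\label{lem:poly}
Let $P$ be a $G$-space or a pair of $G$-spaces, and let $z$ be the tautological line bundle on $B$. For every $\xi\in J^\alpha(P\times B)$, there are finitely many $\xi_i\in J^\star(P)$ such that
\[
av^2\,\xi=\sum_{i\ge0}\xi_i\,\bar z^{\,i}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:J}\ref{J1}, we may replace $B=S(\R^\infty)/{\pm1}$ by $S(\C^\infty)/{\pm1}$, with the conjugation action. This is the circle bundle of the square of the tautological bundle on $\C P^\infty$. Its Euler class is $[2](t)$, and $t$ pulls back to $\bar z$.

By the Gysin sequence, $\psi=p_!\xi\in J^\star(P)[[t]]$ is killed by $[2](t)$, hence by $[2](t)^2$. By \eqref{eq:two}, the coefficients of $[2](t)^2-v^2t^{2q}\varepsilon(t)^2$ lie in the ideal generated by $2$ and the $b_i^2$ with $i\neq q-1$. This ideal kills $a\psi$, by \eqref{eq:pi0} and Lemma \ref{lem:J}\ref{J3}. Therefore $t^{2q}\varepsilon(t)^2\,av^2\psi=0$, and so $av^2\psi=0$.

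Thus $p_!(av^2\xi)=0$, and $av^2\xi$ is pulled back from a power series in $t$. This series is a polynomial by Lemma \ref{lem:J}\ref{J2}.
\end{proof}

Let $\gamma_1=(\gamma,*)$, $\gamma_2=(*,\gamma)$ and $\gamma_\Delta=(\gamma,\gamma)$ be the three nontrivial loops in $B\times B$.

\begin{lemma}\label{lem:norm}
Let $G$ act on $B\times B$ by exchanging the factors. Then $av^2\,\xi[\gamma_\Delta]=0$ for every $\xi\in J^\star(B\times B)$.
\end{lemma}

\begin{proof}
We use the norm of \cite[\S2]{HHR16}. Taking smash squares, with the exchange action, and multiplying in $\MR$ gives a map
\[
\mathcal N:\widetilde{MU}_j(B)\to\widetilde{\MR}_{j\rho}(B\wedge B).
\]
It is additive modulo transfers, so $a\,\mathcal N$ is additive. The norm of a homogeneous element $\lambda\in MU_*$ has underlying class $\pm\lambda^2$. Hence $\mathcal N(\lambda\beta)=\pm\lambda^2\mathcal N(\beta)$ by \ref{R3}.

Let $[\gamma]\in\widetilde{MU}_1(B)$ be the class of $\gamma$. We claim that
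\begin{equation}\label{eq:CF}
v\,[\gamma]\in I\cdot\widetilde{MU}_*(B).
\end{equation}
Indeed, let $\beta_i\in MU_{2i}(\C P^\infty)$ be dual to the powers of $t$, and consider the homology Gysin map $p^!$ of the circle bundle used in Lemma \ref{lem:poly}. It kills $[2](t)\cap\beta_q=\sum_{i=1}^q\lambda_i\beta_{q-i}$, and $p^!\beta_0=[\gamma]$. So \eqref{eq:CF} follows from \eqref{eq:two}.

Applying $a\,\mathcal N$ to \eqref{eq:CF} and using $2a=0$, we see that $av^2\mathcal N[\gamma]$ is a sum of multiples of the $b_i^2$ with $i\ne q-1$. By Lemma \ref{lem:J}\ref{J3}, it pairs to zero with $\widetilde J^\star(B\wedge B)$.

We may assume that $\xi$ is reduced. Then $a\xi$ vanishes on $B\vee B=G_+\wedge B$, so it comes from some $\xi'\in\widetilde J^\star(B\wedge B)$. The image of $\gamma_\Delta$ in $B\wedge B$ is the diagonal $S^1\subset S^1\wedge S^1=S^\rho$ followed by $\gamma\wedge\gamma$. It therefore represents $a\,\mathcal N[\gamma]$, and
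\[
av^2\,\xi[\gamma_\Delta]=\langle\xi',av^2\mathcal N[\gamma]\rangle=0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:nolift}}\label{sub:proof}

Suppose that $u$ is $c$-liftable and that $T^*u\ne0$. Choose a lift and map it to $J$-cohomology. As $N>c+3+8(q-1)$, Lemma \ref{lem:J}\ref{J2} gives $J^{3+c\sigma}(Z,Z^{(N)}\cup Z')=0$. So the resulting class extends to
\[
\theta\in J^{2+c\sigma}(Z,Z').
\]
By \eqref{eq:pi0}, the component of $T^*\theta$ on the top cell of the torus is $a^c$. We will deduce that $a^{c+2}v^4=0$, which contradicts Lemma \ref{lem:J}\ref{J4}.

\medskip\noindent\emph{Step 1: a divided difference.}
We label copies of $B$ by the characters they classify. Put
\[
V_+=BD,\qquad V_-=B(A\times\{\pm1\})=B_x\times B_y\times B_t,\qquad V'=B_x\times(B_y\vee B_t).
\]
Let $V$ be the double mapping cylinder of $V_-\leftarrow BA\to V_+$, where the first map is given by $t=xy$. The character $x$ defines a line bundle on all of $V$. The homomorphisms
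\[
D\times\{\pm1\}\to\Gamma_+,\ (g,z)\mapsto(g,zg),\qquad
A\times\{\pm1\}^2\to\Gamma_-,\ (g,t,z)\mapsto(g,zg,t)
\]
induce a map $j:(V,V')\times B_z\to(Z,Z')$. By Lemma \ref{lem:poly},
\[
av^2\,j^*\theta=\sum_{i\ge0}\theta_i\,\bar z^{\,i}\qquad\text{with }\theta_i\in J^\star(V,V').
\]
Define
\[
\eta=\sum_{i\ge1}\theta_i\,\bar x^{\,i-1}\in J^\star(V,V').
\]

The diagonal matrices give a map $B\times B\to V_+$, under which $\gamma_1$ is the loop of $\delta$. Hence $T=j\circ(\gamma_1\times\gamma)$. We have $\bar z[\gamma]=a$, the higher powers of $\bar z$ vanish on $\gamma$, and $\bar x$ vanishes on $\gamma_1$. Evaluating on the torus gives
\begin{equation}\label{eq:eta}
a\,\eta[\gamma_1]=a\,\theta_1[\gamma_1]=a^{c+1}v^2 .
\end{equation}

Now consider the two sections $z=1$ and $z=x$ of $V_\pm\times B_z\to V_\pm$. Their composites with $j$ are induced by conjugate homomorphisms. Indeed, by \eqref{eq:comm}, one can conjugate by $(1,\delta)\in\Gamma_+$ and by $(1,\kappa,1)\in\Gamma_-$. The composites are therefore homotopic. The two pullbacks of $av^2j^*\theta$ differ by $\bar x\eta$, so $\bar x\eta$ vanishes in $J^\star(V_+)$ and in $J^\star(V_-)$. The map $J^\star(V_-,V')\to J^\star(V_-)$ is injective, because $B\vee B$ is a stable retract of $B\times B$. So $\bar x\eta$ vanishes in $J^\star(V_-,V')$ too.

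Let $p:\Sigma\to V$ be the circle bundle of the complexification of $x$, and put $\Sigma_\pm=p^{-1}(V_\pm)$. The Gysin sequence provides classes
\[
\psi_+\in J^\star(\Sigma_+),\qquad\psi_-\in J^\star(\Sigma_-,p^{-1}(V')),\qquad\text{with}\quad p_!\psi_\pm=\eta|_{V_\pm}.
\]

\medskip\noindent\emph{Step 2: comparison of $\psi_+$ and $\psi_-$.}
Let $\Lambda\to B_x$ be the circle bundle of the complexification of $x$. Restrict everything to
\[
B_x\times S^1\xrightarrow{\ \mathrm{id}\times\gamma\ }B_x\times B_y=BA,
\]
over which the circle bundle is $\Lambda\times S^1$. We claim that
\begin{equation}\label{eq:const}
\text{the restriction of $av^2\psi_+$ to $\Lambda\times S^1$ is pulled back from $S^1$.}
\end{equation}

Apply Lemma \ref{lem:poly} to the factor $B_t$ of $\Sigma_-=\Lambda\times B_y\times B_t$. As $\psi_-$ is a class relative to $\Lambda\times(B_y\vee B_t)$, we get
\[
av^2\psi_-=\sum_{i\ge1}\psi_i\,\bar t^{\,i}\qquad\text{with }\psi_i\in J^\star(\Lambda\times(B_y,*)).
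\]
On $\Lambda\times S^1$ we have $t=xy$ and $\bar x=0$, so $\bar t=\bar y$. Both $\psi_i$ and $\bar y$ vanish on $\Lambda\times\{*\}$. The product of two such classes on $\Lambda\times S^1$ is zero. Hence $av^2\psi_-$ vanishes on $\Lambda\times S^1$.

The classes $\psi_+$ and $\psi_-$ have the same image under $p_!$ on $B_x\times S^1$. So their difference on $\Lambda\times S^1$ is pulled back from $B_x\times S^1$. By Lemma \ref{lem:poly}, $av^2(\psi_+-\psi_-)$ is a polynomial in $\bar x$ with coefficients in $J^\star(S^1)$. As $\bar x=0$ on $\Lambda$, this proves \eqref{eq:const}.

\medskip\noindent\emph{Step 3: evaluation on loops.}
The space $V_+$ is the homotopy quotient of $B\times B$ by the exchange of factors. By Lemma \ref{lem:J}\ref{J1}, we may regard $\psi_+$ as a class on the mapping torus
\[
\Theta=(\mathbb S\times B\times B)\big/\big((\zeta,b,b')\sim(-\zeta,b',b)\big),
\]
where $G$ acts by conjugation on $\zeta$. In the same way we may replace $\Lambda$ by $\mathbb S/{\pm1}$. The map $\Lambda\times S^1\to\Sigma_+$ then becomes $(\pm\zeta,s)\mapsto(\zeta,\gamma_\Delta(s))$. By \eqref{eq:const},
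\[
av^2\,\psi_+[(1,\gamma_\Delta)]=av^2\,\psi_+[(i,\gamma_\Delta)].
\]
The fibre of $\Theta$ over $\zeta=\pm i$ is $B\times B$, and $G$ acts on it by exchanging the factors. So the right-hand side is zero by Lemma \ref{lem:norm}, and
\begin{equation}\label{eq:zero}
av^2\,\psi_+[(1,\gamma_\Delta)]=0 .
\end{equation}

Over the loop $\gamma_1$ the circle bundle is trivial. Its two fixed sections are the loops $(1,\gamma_1)$ and $(-1,\gamma_1)=(1,\gamma_2)$. They lie in the fibre over $\zeta=\pm1$, which is $B\times B$ with the trivial action, and there $\gamma_1-\gamma_2=\gamma_\Delta$. By \eqref{eq:loc},
\[
a\,\eta[\gamma_1]=\psi_+[(1,\gamma_1)]-\psi_+[(1,\gamma_2)]=\psi_+[(1,\gamma_\Delta)].
\]
Together with \eqref{eq:eta} and \eqref{eq:zero}, this gives $a^{c+2}v^4=0$. As $c+2=2q-2$, this contradicts Lemma \ref{lem:J}\ref{J4}. \qed

\section{$\ZC$-sets with no algebraic model in small codimension}\label{sec:4}

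\subsection{Families of Whitney umbrellas}

\begin{defn}
An \emph{umbrella datum} on a space consists of:
\begin{itemize}[nosep]
\item a real line bundle $L$, and real vector bundles $E_1,E_2,F$ of rank $2$;
\item a section $h$ of $L^{\otimes2}$;
\item nowhere zero trace-free homomorphisms $\Phi_i:E_i\to E_i\otimes L$ with $\Phi_i^2=h\cdot\mathrm{id}$, for $i=1,2$;
\item a homomorphism $\phi:E_1\to F$, and a section $w$ of $F\oplus E_2$.
\end{itemize}
The sign of $h$ is well defined. The datum is \emph{admissible} if $\phi$ is invertible wherever $h\ge0$. Put $\Phi=\Phi_1\oplus\Phi_2$ and
\[
\mathcal K=\{e\in E_1\oplus E_2\,:\,e\wedge\Phi e=0\}.
\]
The \emph{locus} of the datum is the set of points $p$ such that $w(p)\in(\phi\oplus\mathrm{id})(\mathcal K_p)$.
\end{defn}

The fibre $\mathcal K_p$ is the union of the real eigenspaces of $\Phi$. It consists of two transverse planes if $h>0$, one plane if $h=0$, and the origin if $h<0$. Hence, for an admissible datum,
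\begin{equation}\label{eq:inj}
\phi\oplus\mathrm{id}\text{ is injective on }\mathcal K .
\end{equation}
Where $h<0$, the bundles $F$ and $E_1$ need not be isomorphic. This is the change of the normal bundle of the handle mentioned in the introduction.

Fix a large integer $l$. Let $\W$ be the set of umbrella data on a point for which $L,E_1,E_2,F$ are subspaces of $\R^l$. Inside an algebraic vector bundle over a product of Grassmannians, $\W$ is defined by $\Phi_i\ne0$ and the single equation $\det\Phi_1=\det\Phi_2$. The determinant is a nondegenerate quadratic form on trace-free $2\times2$ matrices. So $\W$ is nonsingular, and $h=-\det\Phi_1$ is a submersion in any local trivialization. Like every quasi-projective real variety, $\W$ is biregularly isomorphic to an algebraic set \cite[Ch.\,3]{BCR}.

Let $\W^\circ\subset\W$ be the open set of admissible data, and let $\mathcal X\subset\W^\circ$ be the locus of the tautological datum. Every admissible datum on a compact polyhedron is induced by a map to $\W^\circ$, for $l$ large enough.

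\begin{lemma}\label{lem:local}
The set $\mathcal X$ is closed in $\W^\circ$, and it is locally diffeomorphic to open subsets of the product of $\mathcal U\subset\R^5$ with a Euclidean space. Its subsets $\{w\ne0\}$, $\{w=0,\,h\ne0\}$ and $\{w=0,\,h=0\}$ form a Whitney stratification, with codimensions $2$, $4$ and $5$ in $\W^\circ$.
\end{lemma}

\begin{proof}
Where $h<0$, the set $\mathcal X$ is the submanifold $\{w=0\}$. Near a point with $h\ge0$, identify $F$ with $E_1$ by $\phi$ and trivialize $L$. As $\Phi_i$ is not scalar, $E_i$ has a local frame $(\Phi_ie_i,e_i)$. In the corresponding coordinates, $\Phi_i(\xi_i,\zeta_i)=(\zeta_i,h\xi_i)$. The four coordinates of $w$, together with $h$, are part of a coordinate system on $\W$. In these coordinates, the condition $w\wedge\Phi w=0$ defines $\mathcal U$.
\end{proof}

\begin{lemma}\label{lem:datum}
The space $Z$ carries an admissible umbrella datum whose locus is disjoint from $Z'$. On the torus $T$ we have $h>0$, the bundle $L$ is trivial, and the two eigenplane bundles $\nu,\nu'$ of $\Phi$ satisfy $w_2(\nu)+w_2(\nu')\ne0$.
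\end{lemma}

\begin{proof}
On all of $Z$, let $L$, $E_1$ and $E_2$ be associated with the representations $x(g)$, $g$ and $g'$. Let $F=E_1$ outside $B\Gamma_-$, and let $F=y(g)\oplus t$ on $B\Gamma_-$. These bundles glue, because $t=xy$ on $\Gamma_0$. Let $s:Z\to[-1,1]$ be the cylinder coordinate, and put
\[
\Phi_1=\Phi_2=\frac{1+s}{2}\,\delta+\frac{1-s}{2}\,\kappa,\qquad h=s,\qquad\phi=\frac{1+s}{2}\,\mathrm{id},
\]
with $\phi=0$ on $B\Gamma_-$. By \eqref{eq:comm}, these formulas define homomorphisms $E_i\to E_i\otimes L$. We have $\Phi_i^2=s$, since $\delta^2=1$, $\kappa^2=-1$ and $\delta\kappa=-\kappa\delta$.

On each of the first two factors of $B\Gamma_-=B\times B\times BD$, choose a section of the tautological bundle which is nonzero at the base point. Together they give a section of $F$ on $B\Gamma_-$ with no zero on $Z'$. Extend it to a section $w$ of $F\oplus E_2$ on $Z$. As $h<0$ on $Z'$, the locus is disjoint from $Z'$.

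On the torus, $\Phi_i=\delta$. The eigenplanes are spanned by the first, respectively the second, coordinate lines of $E_1$ and $E_2$. Let $\alpha,\beta\in H^1(S^1\times S^1)$ be dual to the loops $(\delta,\delta)$ and $(1,-1)$. The first coordinate lines have classes $\alpha$ and $\alpha+\beta$, and the second ones have classes $0$ and $\beta$. Hence $w_2(\nu)+w_2(\nu')=\alpha\beta\ne0$.
\end{proof}

\subsection{The example in codimension three}

We use the Nash--Tognoli theorem in the following form \cite[Thm.\,2.8.4]{AK92b}. Let $f_0$ be a smooth map from a closed manifold $M_0$ to a nonsingular algebraic set $W$, whose unoriented bordism class is zero. Then there are a nonsingular algebraic set $M$, a diffeomorphism $\iota:M\to M_0$ and a regular map $f:M\to W$ such that $f\circ\iota^{-1}$ is arbitrarily $\mathcal C^\infty$-close to $f_0$. The target need not be compact, since it can be replaced by a nonsingular compactification.

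\begin{thm}\label{thm:main}
Let $q\ge4$ be a power of $2$, let $c=2q-4$, and let $d\ge20q$. There is a compact $\ZC$-set $X\subset\R^{d+3}$ of dimension $d$, locally diffeomorphic to open subsets of $\mathcal U\times\R^{d-3}$, such that $[X]$ is not $c$-liftable.

Consequently, if $Y\subset\R^{d+c}$ is a compact algebraic set of dimension $d$, then no continuous map $Y\to X$ sends $[Y]$ to $[X]$.
\end{thm}

\begin{proof}
Let $N=10q$. The pair $(Z^{(N)},Z'^{(N)})$ is homotopy equivalent to a pair $(P,P')$ of compact polyhedra of dimension at most $N$. Pull back to $P$ the datum of Lemma \ref{lem:datum}. It is induced by a map $f_0:P\to\W^\circ$ with $f_0(P')\cap\mathcal X=\varnothing$.

As $d+2\ge2N+1$, we can embed $P$ in $\R^{d+2}$. Let $U$ be a compact smooth neighborhood which retracts onto $P$, and extend $f_0$ to $U\times[0,1]$ by the retraction. Let $M_0\subset\R^{d+3}$ be the boundary of $U\times[0,1]$, with its corners smoothed. It is a closed hypersurface containing $P$, and $f_0|_{M_0}$ is null-bordant. After a small perturbation, $f_0|_{M_0}$ is smooth and transverse to the strata of $\mathcal X$.

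Apply the theorem quoted above, and identify $M$ with $M_0$ as smooth manifolds. If the approximation is close enough, the regular map $f$ takes values in $\W^\circ$ and is transverse to the strata of $\mathcal X$. Moreover $f(P')\cap\mathcal X=\varnothing$, and the properties of the torus in Lemma \ref{lem:datum} persist. Put $X_0=f^{-1}(\mathcal X)$. This is a compact subset of $M$ with the local structure described in Lemma \ref{lem:local}.

Approximate $\iota:M\to\R^{d+3}$ by a polynomial map $\iota'$ which is a smooth embedding, and put $X=\iota'(X_0)$. By \eqref{eq:inj}, $X$ is the image of the algebraic set
\[
\{(p,e)\in M\times\R^{2l}\,:\,e\in\mathcal K_{f(p)},\ (\phi\oplus\mathrm{id})(e)=w(f(p))\}
\]
under the injective regular map $(p,e)\mapsto\iota'(p)$. So $X$ is a $\ZC$-set by \cite[Prop.\,3.3]{CMS26}.

Let $u\in H^2(M,M\setminus X_0)$ be dual to the cycle formed by the $d$-dimensional part of $X_0$. Over $\{h>0\}\subset M$, consider the double cover given by the choice of an eigenplane of $\Phi$. On this cover, the component of $(\phi\oplus\mathrm{id})^{-1}w$ in the chosen eigenplane vanishes transversally. Its zero set maps onto $X_0\cap\{h>0\}$, and the map is one-to-one where $w\ne0$. Hence, over $\{h>0\}$, the class $u$ is the transfer of $w_2$ of the eigenplane bundle. By Lemma \ref{lem:datum},
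\[
T^*u=w_2(\nu)+w_2(\nu')\ne0 .
\]
In particular $\dim X=d$. As $P'\cap X_0=\varnothing$, the class $u$ restricts to the pair $(P,P')$. By Theorem \ref{thm:nolift}, $u$ is not $c$-liftable.

The closed hypersurface $\iota'(M)$ has trivial normal bundle in $\R^{d+3}$. So the Alexander dual of $[X]$ is the suspension of $u$, and $[X]$ is not $c$-liftable. The last assertion follows from Theorem \ref{thm:lift}.
\end{proof}

\subsection{Hypersurfaces and germs}

Let $X\subset\R^{d+3}$ and $c$ be as in Theorem \ref{thm:main}.

\begin{prop}\label{prop:hyp}
There is a compact $\ZC$-set of pure dimension $d+3$ in $\R^{d+4}$ which is not homeomorphic to any algebraic subset of $\R^{d+c}$.
\end{prop}

\begin{proof}
By \cite[Prop.\,3.18]{CMS26}, $X$ is the zero set of a $\ZC^1$-function $r\ge0$ on $\R^{d+3}$. After multiplying by a power of $1+\|p\|^2$, we may assume that $r$ is proper. Let $\epsilon>0$ be a regular value of $r$, so small that $\{r\le\epsilon\}$ retracts onto $X$. Put
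\[
\widehat X=\{(p,s)\in\R^{d+3}\times\R\,:\,s^2=r(p)(\epsilon-r(p))\}.
\]
This is a compact $\ZC$-set which contains $X=X\times\{0\}$ as a retract. Outside $X$ it is a manifold of dimension $d+3$. Near $X$ it consists of two copies of an open subset of $\R^{d+3}$ glued along $X$.

Let $X^\circ$ be the $d$-dimensional stratum of $X$. For $p\in X^\circ$, the link of $\widehat X$ at $p$ satisfies
\[
\chi(\lk_p\widehat X)=2\chi(S^{d+2})-\chi(S^{d-1})\equiv\chi(S^{d+2})+2\pmod 4 .
\]
Hence the set
\[
Q=\{p\in\widehat X\,:\,\chi(\lk_p\widehat X)\not\equiv\chi(S^{d+2})\bmod4\}
\]
satisfies $X^\circ\subset Q\subset X$. It is defined by local homology, so it depends only on the topology of $\widehat X$.

Suppose that $\widehat X$ is homeomorphic to an algebraic set $Y\subset\R^{d+c}$, and identify the two spaces. By Coste and Kurdyka \cite{CK92}, on each irreducible algebraic subset of $Y$ the function $\chi(\lk_pY)$ is constant mod $4$ outside a proper algebraic subset. By Noetherian induction, $Q$ is a $\ZC$-subset of $Y$. Its dimension is $d$. So its Zariski closure $Y'\subset Y$ has dimension $d$, and $\dim(Y'\setminus Q)<d$.

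Thus $[Y']$ comes from a class on the closure of $Q$, which lies in $X$. This class is locally nonzero on a dense subset of $X^\circ$, so its image in $H_d(X)$ is $[X]$. The retraction $\widehat X\to X$ therefore sends $[Y']$ to $[X]$, contradicting Theorem \ref{thm:main}.
\end{proof}

\begin{prop}\label{prop:germ}
The cone $C=\{(sp,s):p\in X,\ s\in\R\}$ is a closed $\ZC$-subset of $\R^{d+4}$. Its germ at the origin is not homeomorphic to any germ of real analytic subset of $\R^{d+c}$.
\end{prop}

\begin{proof}
The cone is closed because $X$ is compact. It is a $\ZC$-set because $(p,s)\mapsto(sp,s)$ is biregular on $\{s\ne0\}$.

Suppose that $(C,0)$ is homeomorphic to an analytic germ $(Y,0)\subset(\R^{d+c},0)$. By Mostowski's theorem in the form of \cite[Thm.\,1.1]{BPR17}, a homeomorphism of $(\R^{d+c},0)$ takes $Y$ to an algebraic germ. So we may assume that $Y$ is algebraic. Its intersection $Y'$ with a small sphere centered at $0$ is a compact algebraic subset of $\R^{d+c}$ of dimension $d$.

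The homeomorphism matches the local fundamental classes in $H_{d+1}(Y,Y\setminus\{0\})$ and $H_{d+1}(C,C\setminus\{0\})$. Their boundaries are the fundamental classes of the links. Hence the composite
\[
Y'\to C\setminus\{0\}\simeq X\sqcup X
\]
sends $[Y']$ to $([X],[X])$. By Theorem \ref{thm:lift}, this class is $c$-liftable. So is its first component $[X]$, contradicting Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $q$ be the least power of $2$ with $2q\ge k+8$. Then $4\le q\le k+7$, so $n-4\ge20q$, and $c=2q-4\ge k+4$. Part (i) is Theorem \ref{thm:main} with $d=n-3$. Parts (ii) and (iii) are Propositions \ref{prop:hyp} and \ref{prop:germ} with $d=n-4$. In each case $d+c\ge n+k$.
\end{proof}

We have not tried to optimize the constants, and we leave the following open.

\begin{question}
What is the least $n$ with $\mu(n)>n$? Does $\mu(n)/n$ tend to $2$?
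\end{question}

\end{document}
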